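# Integral points on two neighbours of the sum of three cubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the affine cubic threefolds $V_k$ given by $x_1^3+x_2^3+x_3^3+x_4^3=k$. We show that Schinzel's Hypothesis H implies that every integer $k$ is a sum of four cubes, including the open classes $k\equiv\pm4 \pmod 9$, and that $V_k(\mathbb Z)$ is Zariski dense for $k\ne0$. The hypothesis is applied only to pairs of explicit sextic polynomials. We also show, unconditionally, that the critical ternary form $x^2+y^3+z^6$ represents a positive proportion of the integers.

## 1. Introduction

Which integers does a cubic polynomial $F$ represent? Following Ghosh and Sarnak [GS], call $k$ *admissible* if $F=k$ has no congruence obstruction. Call $F$ *perfect* if the integral points on $F=k$ are Zariski dense for all but finitely many admissible $k$.

Three variables is the critical case, in which the mean number of solutions grows only logarithmically. It is proved in [GS] that the Markoff form
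$$M(\mathbf x)=x_1^2+x_2^2+x_3^2-x_1x_2x_3$$
represents almost all admissible integers but is not perfect; see [Mis] for a quantitative version. That argument needs the cubic part of $F$ to be reducible. For the sum of three cubes, whose curve at infinity is smooth of genus one, it is not even known that a positive proportion of the integers are represented. We consider the two nearest relatives of that form, obtained by adding a variable or by changing the exponents.

The first is
$$V_k:\qquad x_1^3+x_2^3+x_3^3+x_4^3=k. \tag{1.1}$$
Nonsingular cubic forms in ten or more variables are perfect [BHB], and Hooley conjectured that four variables suffice (see [Ho2] and [GS, §1]). For (1.1) every $k$ is admissible, and solubility for all $k$ is the classical *four cubes problem* [Mo1]. Davenport [Da] proved solubility for almost all $k$. Demjanenko [De] proved it for all $k\not\equiv\pm4\pmod 9$, using polynomial identities (see also [Re]). In the two remaining classes, identities of low degree have been ruled out [Sc], [Mo2], [CM]. To our knowledge, these classes have not previously been reached under any standard conjecture.

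We recall the conjecture of [SS].

**Hypothesis H.** *Let $f_1,\dots,f_r\in\mathbb Z[t]$ be irreducible over $\mathbb Q$, with positive leading coefficients. Suppose that no prime divides every value of $f_1\cdots f_r$. Then the $f_i(t)$ are simultaneously prime for infinitely many positive integers $t$.*

**Theorem 1.1.** *Assume Hypothesis H.*

*(i) Every integer is a sum of four integer cubes.*

*(ii) For every $k\neq0$, $V_k(\mathbb Z)$ is Zariski dense in $V_k$. In particular, the sum of four cubes is perfect.*

The hypothesis enters only through the following unconditional statement. Put $\delta=1$ if $k$ is even and $\delta=2$ if $k$ is odd.

**Theorem 1.2.** *For each $k\ne0$ there are infinitely many pairs of sextic polynomials $P,Q\in\mathbb Z[t]$ which satisfy the assumptions of Hypothesis H and have the following property. If $t\ge0$ is an integer for which $P(t)$ and $Q(t)$ are both prime, then (1.1) has infinitely many integral solutions with $|x_1+x_2|=\delta P(t)$ and $|x_3+x_4|=Q(t)$.*

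A diagonal form $x^a+y^b+z^c$ is critical when $1/a+1/b+1/c=1$. The exponents are then $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, and in each case the curve at infinity is smooth of genus one. When a square is present, the best lower bounds we know for the number of values up to $N$ come from Hooley's $\Delta$-function [Ro], [BT], and they lose at least a power of $\log\log N$. In one case we obtain the true order.

**Theorem 1.3.** *The number of integers $n\le N$ of the form $x^2+y^3+z^6$, with $x,y,z$ positive integers, is $\gg N$ as $N\to\infty$.*

**Remark 1.4.**

(a) The threefold $V_k$ is fibred by surfaces of Markoff type. Put $\sigma=\sum x_i$, and let $z_1,z_2,z_3$ be the sums $x_1+x_2-x_3-x_4$, $x_1-x_2+x_3-x_4$ and $x_1-x_2-x_3+x_4$. Then
$$16k=\sigma^3+3\sigma(z_1^2+z_2^2+z_3^2)+6z_1z_2z_3 .$$
The fibre $\sigma=-2$ is $M(\mathbf z)=-(8k+4)/3$. There the units acting on the conics $z_1=\text{const}$ are small and explicit, and they give the Markoff morphisms. We let $\sigma$ grow instead, and use fundamental units about which we know only a quadratic invariant.

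(b) Hypothesis H has been applied to conic bundles since [CTS], and to integral points in [Gu] and [Mit]. The closest antecedent of our argument is Harpaz's adaptation [Ha] of Swinnerton-Dyer's descent [SD] to norm one tori; see also [Up]. That method treats conics $ax^2+by^2=1$, whose ideal classes have order at most two. The conics on $V_k$ have no such property in general. The new step is to find rational curves in the base along which they do.

(c) Theorem 1.1 is conditional, and we have not been able to remove the hypothesis. Proposition 3.3 shows that, in the open classes, one cannot simplify the construction by making $P$ constant.

(d) The proof of Theorem 1.3 bounds a second moment at the square-root barrier. It uses the dilation of major arcs found in [LZ] and [BW], applied to a set of integers with prime factors at every scale, as in [MR]. It does not give the cases $(2,4,4)$ or $(3,3,3)$.

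**Notation.** We write $\left(\frac{\cdot}{\cdot}\right)$ for the Jacobi symbol and $\operatorname{ord}_p$ for the $p$-adic valuation.

## 2. The descent argument

Write
$$x_1,x_2=\tfrac12(A\pm y_1),\qquad x_3,x_4=\tfrac12(-B\pm y_2).$$
Then (1.1) becomes a family of conics over the $(A,B)$-plane:
$$A^3-B^3+3(Ay_1^2-By_2^2)=4k. \tag{2.1}$$
Integral points correspond to integral solutions with $y_1\equiv A$ and $y_2\equiv B\pmod 2$.

We compare (2.1) with the twisted equation
$$A^3-B^3-3(s^2-ABw^2)=4k. \tag{2.2}$$
One passes between them using a solution of
$$B\eta^2-A\xi^2=1. \tag{2.3}$$
The solubility of (2.3) comes from a classical argument of Legendre and Dirichlet, which we recall.

**Lemma 2.1.** *Let $P$ and $B$ be primes with $\left(\frac BP\right)=1$. Suppose that either*

*(i) $A=P$ and $P\equiv B\equiv3\pmod4$, or*

*(ii) $A=2P$, $P\equiv5\pmod 8$ and $B\equiv3\pmod8$.*

*Then (2.3) has infinitely many integral solutions. In each of them $\xi$ is odd, while $\eta$ is even in case (i) and odd in case (ii).*

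*Proof.* Let $(X,Y)$ be the least positive solution of $X^2-ABY^2=1$. Since $AB\equiv1$ or $2\pmod4$, $Y$ is even and $X$ is odd. The coprime integers $(X\pm1)/2$ have product $AB(Y/2)^2$. Hence
$$b\eta^2-a\xi^2=1,\qquad ab=AB,\qquad \xi\eta=Y/2,$$
with $a,b,\xi,\eta$ positive. By minimality, $b\ne1$. Reducing modulo $B$ gives $\left(\frac bB\right)=1$ if $B\mid a$, and $\left(\frac aB\right)=-1$ if $B\mid b$.

In case (i), $\left(\frac PB\right)=-1$, and so $b=B$.

In case (ii), $\left(\frac PB\right)=1$ and $\left(\frac 2B\right)=-1$. This leaves
$$(a,b)=(2B,P),\quad(2,PB),\quad(2P,B).$$
The first two require $\left(\frac{-2B}P\right)=1$ and $\left(\frac{-2}P\right)=1$ respectively, and both symbols equal $-1$. So again $b=B$.

Multiplying by powers of $X+Y\sqrt{AB}$ gives infinitely many solutions. The parities follow by reducing (2.3) modulo $8$. ∎

**Lemma 2.2.** *Let $A,B$ be as in Lemma 2.1, and suppose that (2.2) holds with $s$ and $w$ odd integers. Then the fibre of $V_k$ above $(A,B)$ is an irreducible conic with infinitely many integral points.*

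*Proof.* For a solution of (2.3), put
$$y_1=s\xi+Bw\eta,\qquad y_2=Aw\xi+s\eta.$$
Then
$$Ay_1^2-By_2^2=(A\xi^2-B\eta^2)(s^2-ABw^2)=-(s^2-ABw^2),$$
so (2.1) holds. The parities in Lemma 2.1 give $y_1\equiv A$ and $y_2\equiv B\pmod2$.

Since $AB$ is not a square, $s^2-ABw^2\neq0$. So the conic is irreducible and the map $(\xi,\eta)\mapsto(y_1,y_2)$ is injective. ∎

## 3. Parametric solutions of the twisted equation

With $e=A-B$, equation (2.2) reads
$$e^3+3\big((e+w^2)AB-s^2\big)=4k. \tag{3.1}$$
If $e+w^2$ is a square, the quadratic form in $A+B$ and $s$ occurring here splits, and we may set one of its factors equal to a constant.

Accordingly, let $u,v$ be positive integers, and put
$$T=4k+3u^2,\qquad e=v^2-w^2.$$
Define polynomials $A,B,s\in\mathbb Q[w]$ by
$$\begin{aligned}
6uvA&=T-e^3+\tfrac34v^2e^2+3uve=4k-e^3+3\left(u+\tfrac12ve\right)^2,\\
6uvB&=T-e^3+\tfrac34v^2e^2-3uve,\\
s&=\tfrac12v(A+B)-u.
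\end{aligned} \tag{3.2}$$
Then $A-B=e$, and $A,B$ are sextics with positive leading coefficient.

**Lemma 3.1.** *The polynomials (3.2) satisfy (2.2) identically in $w$.*

*Proof.* We have
$$v^2AB-s^2=\tfrac14v^2(A+B)^2-s^2-\tfrac14v^2e^2=uv(A+B)-u^2-\tfrac14v^2e^2.$$
Also $3uv(A+B)=T-e^3+\frac34v^2e^2$. Hence $3(v^2AB-s^2)=4k-e^3$, which is (3.1). ∎

For example, $k=13$ and $(u,v,w)=(3,4,3)$ give $(A,B,s)=(8,1,15)$. The solution $(\xi,\eta)=(1,3)$ of (2.3) then yields
$$13=16^3+(-8)^3+34^3+(-35)^3.$$

**Lemma 3.2.** *Fix $k$ and $u$ with $T\ne0$ and $T+9u^2\ne0$. For all large $v$, the polynomials $A$ and $B$ are irreducible over $\mathbb Q$.*

*Proof.* Up to a constant factor they are $c_\pm(v^2-w^2)$, where
$$c_\pm(X)=X^3-\tfrac34v^2X^2\mp3uvX-T.$$
If $\beta$ is a rational root of $c_\pm$, then $4\beta$ is a root of $X^3-3v^2X^2\mp48uvX-64T$, and so is a nonzero integer dividing $64T$. This is impossible for large $v$, because the quadratic term dominates. So a root $\beta$ generates a cubic field.

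The norm of $v^2-\beta$ is $c_\pm(v^2)$, and
$$4c_\pm(v^2)=(v^3\mp6u)^2-4(T+9u^2).$$
This is not a square for large $v$. Hence $\sqrt{v^2-\beta}$ has degree six. ∎

The next result is not needed later. It concerns the class $k\equiv4\pmod 9$, where all the $x_i$ in (1.1) must be $1$ modulo $3$, so that $A\equiv2$ and $B\equiv1\pmod3$.

**Proposition 3.3.** *Let $k\equiv4\pmod9$, and let $A\equiv2\pmod3$ be an integer. Suppose that $B,s,w\in\mathbb Q[t]$ satisfy (2.2) and that $B(0)$ is an integer congruent to $1$ modulo $3$. Then $B$ is constant.*

*Proof.* We have $A^3-4k=\beta^3$ with $\beta\in1+3\mathbb Z_3$, and $\beta^3-B^3=3(s^2-ABw^2)$. Let $E=\mathbb Q_3(\omega)$, where $\omega$ is a primitive cube root of unity. The unit $A\omega\beta$ has residue $-1$ in $\mathbb F_3$, so $L=E(\sqrt{A\omega\beta})$ is the unramified quadratic extension of $E$.

Suppose that $B$ is not constant. Let $\pi\in E[t]$ be a monic irreducible factor of $B-\omega\beta$ of odd multiplicity. Then $\pi$ divides $s^2-ABw^2$ to odd order, so $A\omega\beta$ is a square modulo $\pi$. Hence $\pi$ is a norm from $L[t]$.

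It follows that $B-\omega\beta$ is a rational constant times a norm from $L[t]$. Its value at $0$ therefore has even valuation in $E$. But $B(0)-\omega\beta=(B(0)-\beta)+\beta(1-\omega)$ has valuation one. ∎

## 4. Local solutions in $\mathbb Z_p$

Let $k\neq0$. Replacing $k$ by $-k$ if necessary, we assume that $k\equiv0,1,2,3$ or $4\pmod9$.

### 4.1. The choice of $u$ and $v$

We take $u=u_0\ell$ and $v=v_0q$, where $\ell$ and $q$ are primes. The positive integers $u_0,v_0$ are composed of $2$ and $3$, with
$$(\operatorname{ord}_2u_0,\operatorname{ord}_2v_0)=\begin{cases}(1,0)&k\text{ even},\\(0,2)&k\text{ odd},\end{cases}$$
$$(\operatorname{ord}_3u_0,\operatorname{ord}_3v_0)=\begin{cases}(0,0)&k\equiv0,1,3\pmod9,\\(1,1)&k\equiv2\pmod9,\\(1,0)&k\equiv4\pmod9.\end{cases}$$

Fix a prime $r\ge23$ with $\left(\frac{-3k}r\right)=1$. There is a unit class modulo $r^2$ such that $\operatorname{ord}_rT=1$ whenever $u$ lies in it. By Dirichlet's theorem we may therefore fix a prime $\ell>13$ with
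$$\ell\equiv2\pmod3,\qquad\ell\nmid kr,\qquad\operatorname{ord}_rT=1.$$
Since $T\equiv T+9u^2\equiv4k\pmod\ell$, Lemma 3.2 applies.

There are at least $(\ell-3)/2>5$ elements $\lambda\in\mathbb F_\ell$ for which $k(1-4\lambda^2)$ is a nonzero square. Fix one with $\lambda^2\notin\{0,1,\frac12\}$. We require of the prime $q$ that:

(a) $q\equiv2\pmod3$, and $v^6\equiv16k\pmod{27}$ if $k\equiv4\pmod9$;

(b) $uv/2\equiv k+3\pmod4$ if $k$ is even;

(c) $v^6(1-\lambda^2)^2(1-4\lambda^2)\equiv16k\pmod\ell$;

(d) $\left(\frac{-T}q\right)=1$.

Condition (a) can be met because $2^6,5^6,8^6\equiv10,19,1\pmod{27}$. Condition (c) can be met because every square in $\mathbb F_\ell$ is a sixth power.

Thus (a)–(c) hold on a unit class modulo $72\ell$. Refine this class by fixing $q$ modulo each prime factor of $T$ other than $2$, $3$ and $r$. As $\operatorname{ord}_rT=1$, quadratic reciprocity shows that (d) then holds on a suitable unit class modulo $r$.

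So infinitely many primes $q$ satisfy (a)–(d). We take any of them that is large enough for Lemma 3.2 and does not divide $6\ell T$.

### 4.2. The local conditions

For odd $p$, call $w\in\mathbb Z_p$ *good* if $A(w)$ and $B(w)$ are $p$-adic units. Call $w\in\mathbb Z_2$ *good* if it is odd and
$$\begin{cases}A\equiv B\equiv3\pmod4&k\text{ even},\\A\equiv10\pmod{16},\quad B\equiv3\pmod8&k\text{ odd}.\end{cases}$$
These are open conditions. For good $w\in\mathbb Z_2$, (3.2) shows that $s$ is odd.

**Proposition 4.1.** *For every prime $p$ there is a good $w\in\mathbb Z_p$. For $p=r$, one may also prescribe the value $\pm1$ of $\left(\frac{w^2-v^2}r\right)$.*

*Proof.* Write $\Phi=6uvA$. We treat the primes in turn.

*Primes $p\nmid6uvT$.* Take $w=v$. Then $e=0$ and $A=B=T/6uv$.

*Primes $p\mid T$ with $p\geq5$.* These do not divide $uv$. Taking $w=v/2$ gives $e=3v^2/4$ and $A\equiv-B\equiv e/2\pmod p$, so this $w$ is good.

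For $p=r$, note that $6uvA$ and $6uvB$ are congruent to $-e(e^2-\frac34v^2e\mp3uv)$ modulo $r$. At most $8$ residues $w$ annihilate one of the two quadratic factors. Each sign of $\left(\frac{w^2-v^2}r\right)$ is taken by at least $(r-3)/2\ge10$ residues, so each is taken by a good one.

*The primes $q$ and $\ell$.* Modulo $q$ we have $\Phi\equiv w^6+T$. This has a simple root by (a) and (d).

Modulo $\ell$, at $w=\lambda v$, we have
$$\Phi\equiv4k-\tfrac14v^6(1-\lambda^2)^2(1-4\lambda^2)\equiv0,\qquad\frac{d\Phi}{dw}\equiv6wev^2\left(\tfrac12-\lambda^2\right)\not\equiv0.$$

In both cases $\operatorname{ord}_p(6uv)=1$. By Hensel's lemma, $A$ takes every value in $\mathbb Z_p$ on the residue class of the root. Since $e$ is constant modulo $p$ on that class, we can arrange $A\not\equiv0,e\pmod p$.

*The prime $3$.* If $k\equiv0$ or $3\pmod9$, take $w=v$. Then $A=B=T/6uv$, and this is a unit because $T\equiv3$ or $6\pmod9$.

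If $k\equiv1$ or $4\pmod9$, take $w=0$, so that
$$\Phi=4k-\tfrac14v^6+3u^2+3uv^3.$$
The sum of the first three terms is divisible by $9$ when $k\equiv1$, and by $27$ when $k\equiv4$, using (a). In both cases $A\equiv v^2/2\equiv2$ and $B\equiv1\pmod3$.

If $k\equiv2\pmod9$, then $e=-1+3\tau$ runs over $-1+3\mathbb Z_3$ as $w$ runs over the units. Now $\Phi/9$ lies in $\mathbb Z_3[\tau]$ and is congruent to $(4k+1)/9-\tau$ modulo $3$. Hence $A$ takes every value in $\mathbb Z_3$. Choose $A\equiv1\pmod 3$; then $B\equiv2\pmod3$.

*The prime $2$.* If $k$ is even, take any odd $w$. Then $8\mid e$, and
$$\Phi/4=k-\tfrac14e^3+3\left(\tfrac12u+\tfrac14ve\right)^2\equiv k+3\pmod4.$$
By (b), $A\equiv B\equiv3\pmod4$.

If $k$ is odd, then $e$ runs over $-1+8\mathbb Z_2$ as $w$ runs over the units. On this class $\Phi\equiv4+1+3\equiv0\pmod8$, and $d\Phi/de$ is odd. So $\Phi$ takes every value in $8\mathbb Z_2$. Since $\operatorname{ord}_2(6uv)=3$, we can choose $A\equiv10\pmod{16}$. Then $B=A-e\equiv3\pmod8$. ∎

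## 5. Proof of Theorems 1.2 and 1.1

### 5.1. Quadratic reciprocity

Keep the choices of Section 4. Let $\Sigma$ be the set of primes other than $r$ that divide $6uvT$, and put $\Pi=8\prod_{p\in\Sigma}p$. For each $p\in\Sigma$, choose a good $w_p\in\mathbb Z_p$ with $w_p^2\ne v^2$.

Let $m$ be a product of sufficiently high powers of the primes in $\Sigma$, and let $w_0$ be an integer congruent to each $w_p$ modulo the $p$-part of $m$. The denominators in (3.2) involve only primes in $\Sigma$. So on the progression $w=w_0+mt$ the following hold.

1. $A/\delta$ and $B$ are polynomials in $t$ with integer coefficients. Their values are prime to $\Pi$ and constant modulo $\Pi$.
2. $w$ is good at $2$, and $s$ is an odd integer.
3. $w^2-v^2=hf$, where $h$ is a fixed positive integer composed of primes in $\Sigma$, and the integer $f$ is prime to $\Pi$ and constant modulo $\Pi$.

**Lemma 5.1.** *There is a constant $\epsilon=\pm1$ such that, for all large $w$ in this progression with $r\nmid w^2-v^2$,*
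$$\left(\frac B{A/\delta}\right)=\epsilon\left(\frac{w^2-v^2}r\right).$$

*Proof.* Put $P=A/\delta$, and let $\doteq$ denote equality up to a sign independent of $w$. For large $w$, both $P$ and $f$ are positive and odd. By (3.2),
$$6\delta uvP\equiv T\pmod f,$$
and $f$ is prime to $6uvT$. In particular, $f$ is prime to $P$.

Since $B=A+hf$, and $P$ and $f$ are constant modulo $\Pi$, reciprocity gives
$$\left(\frac BP\right)=\left(\frac{hf}P\right)\doteq\left(\frac Pf\right)=\left(\frac{6\delta uvT}f\right).$$
The integer $6\delta uvT/r$ is composed of primes in $\Sigma$. So the last symbol is
$$\doteq\left(\frac rf\right)\doteq\left(\frac fr\right)\doteq\left(\frac{hf}r\right).\qquad∎$$

### 5.2. Proof of Theorem 1.2

By Proposition 4.1, we may choose a large positive $w_1\equiv w_0\pmod m$ which is good at $r$ and has $\left(\frac{w_1^2-v^2}r\right)=\epsilon$. Put
$$P(t)=A(w_1+mrt)/\delta,\qquad Q(t)=B(w_1+mrt).$$
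These are sextics in $\mathbb Z[t]$ with positive leading coefficients, and they are irreducible by Lemma 3.2.

No prime dividing $mr$ divides $P(0)Q(0)$. For any other prime $p$, choose $t$ with $w_1+mrt\equiv v\pmod p$. Then $\delta P(t)\equiv Q(t)\equiv T/6uv\not\equiv0\pmod p$. So $P$ and $Q$ satisfy the assumptions of Hypothesis H.

Suppose that $P(t)$ and $Q(t)$ are prime for some $t\ge0$. Lemma 5.1 gives $\left(\frac{Q(t)}{P(t)}\right)=1$, and goodness at $2$ gives the congruences required in Lemma 2.1. By Lemmas 3.1 and 2.2, the fibre above $(\delta P(t),Q(t))$ has infinitely many integral points.

The pair $(P,Q)$ parametrizes a curve $\Gamma_q$ in the $(A,B)$-plane. On this curve, $A+B$ is a cubic polynomial in $A-B$ with leading coefficient $-1/3uv$. So distinct primes $q$ give distinct irreducible curves, and we obtain infinitely many pairs. ∎

### 5.3. Zariski density

Assume Hypothesis H. Part (i) of Theorem 1.1 is trivial for $k=0$ and follows from Theorem 1.2 otherwise.

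For part (ii), each of the infinitely many curves $\Gamma_q$ contains infinitely many points $(\delta P(t),Q(t))$ with $P(t)$ and $Q(t)$ prime. These points are therefore Zariski dense in the plane. By Lemma 2.2, the closure of $V_k(\mathbb Z)$ contains the whole conic above each of them.

A closed set of dimension at most two can contain whole fibres only above a set of dimension at most one. So the closure of $V_k(\mathbb Z)$ has dimension three. As $V_k$ is irreducible, the closure is $V_k$. ∎

## 6. Proof of Theorem 1.3

The notation in this section is independent of the preceding ones. We write $e(\alpha)=e^{2\pi i\alpha}$, $Y=N^{1/3}$ and $Z=N^{1/6}$. We use three known results.

- For $j=3$ and $j=6$, the equation $a^j+b^j=c^j+d^j$ has $O(X^2)$ solutions in positive integers up to $X$ ([Ho1], [SW]).
- For $2\le P<P'\le Y$, the number of $y\le Y$ with no prime factor in $(P,P']$ is $O(Y\log P/\log P')$ ([HR, Theorem 2.2]).
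- Let $g(\alpha)=\sum_{1\le z\le Z}e(\alpha z^6)$. If $(a,q)=1$ and $L=q+N|q\alpha-a|$, then by [Va, Theorems 4.1 and 4.2],
$$g(\alpha)\ll ZL^{-1/6}+L^{1/2+\varepsilon}. \tag{6.1}$$

### 6.1. Reduction to a mean value

Let $K$ be a large constant and put $\kappa=1/(100K)$. Define
$$P_1=2,\qquad\log P_{i+1}=Ki^2\log P_i.$$
Consider the interval $I_*=(N^\kappa,N^{1/100}]$, together with those intervals $I_i=(P_i,P_{i+1}]$ for which $P_{i+1}\le N^{1/100}$. Let $\mathcal Y$ be the set of positive $y\le Y$ having a prime factor in each of these intervals. The sieve bound shows that $O(Y/K)$ integers are excluded. Fix $K$ so that $|\mathcal Y|\ge Y/2$. Put
$$f(\alpha)=\sum_{y\in\mathcal Y}e(\alpha y^3),\qquad\theta(\alpha)=\sum_{x\in\mathbb Z}e^{-\pi x^2/N}e(\alpha x^2).$$

Let $r(n)$ count the representations $n=x^2+y^3+z^6$ with $1\le x\le\sqrt N$, $y\in\mathcal Y$ and $1\le z\le Z$. Then $r$ is supported on $n\le3N$, and
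$$\sum_nr(n)\gg N,\qquad\sum_nr(n)^2\ll\int_0^1|\theta fg|^2\,d\alpha.$$
By Cauchy's inequality, it suffices to show that this integral is $O(N)$.

Let $\mathfrak M(R)\subset\mathbb R/\mathbb Z$ be the union of the arcs $|q\alpha-a|\le R/N$ with $1\le q\le R$ and $(a,q)=1$. Put $\mathfrak N(R)=\mathfrak M(R)\setminus\mathfrak M(R/2)$. By Dirichlet's approximation theorem, the sets $\mathfrak N(R)$ with $R=2^{-h}\sqrt N\ge1$ and $h=0,1,\dots$ cover the circle. On $\mathfrak N(R)$ we have $q+N|q\alpha-a|\asymp R$.

For $\alpha\in\mathfrak N(R)$, put $\tau=1/N-2i(\alpha-a/q)$. Poisson summation gives
$$\theta(\alpha)=\frac1{q\sqrt\tau}\sum_{m\in\mathbb Z}e^{-\pi m^2/q^2\tau}\sum_{x\bmod q}e\left(\frac{ax^2+mx}q\right).$$
The Gauss sums are $O(\sqrt q)$, and $\operatorname{Re}(1/q^2\tau)\ge1/5$. Hence $|\theta|^2\ll1/(q|\tau|)\ll N/R$. It therefore suffices to prove that
$$\sum_R\frac{J(R)}R\ll1,\qquad\text{where}\quad J(R)=\int_{\mathfrak N(R)}|fg|^2\,d\alpha. \tag{6.2}$$

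### 6.2. Two lemmas

The first lemma is a variant of one due to Brüdern [Br].

**Lemma 6.1.** *Let $\mathfrak M(R;d)$ be the union of the arcs of $\mathfrak M(R)$ with $d\mid q$. Then*
$$\int_{\mathfrak M(R;d)}|g|^4\ll\frac RN\left(\frac{RZ^2}d+Z^4N^\varepsilon\right).$$
*Moreover, for $R\le Y$,*
$$\int_{\mathfrak M(R)}|f|^2\ll\frac{R^{1+\varepsilon}Y^2}N.$$

*Proof.* Let $G(\alpha)=\sum_nc(n)e(\alpha n)$ be a nonnegative trigonometric polynomial. Summing over $a$ produces Ramanujan sums, which are bounded by $(q,n)$. Hence
$$\int_{\mathfrak M(R;d)}G\ll\frac RN\Big(\frac{Rc(0)}d+\log2R\sum_{n\ne0}|c(n)|\sum_{b\mid n,\ b\le R}1\Big).$$
For $G=|g|^4$, use $c(0)\ll Z^2$ and the divisor bound.

For $G=|f|^2$, we have $c(0)\le Y$. The double sum is $O\big(Y^2\sum_{b\le R}\rho(b)\big)$, where $\rho(b)$ is the proportion of pairs modulo $b$ with $y^3\equiv y'^3$. The function $\rho$ is multiplicative. The sum $\sum_{j\ge1}\rho(p^j)$ is the mean of $\operatorname{ord}_p(y^3-y'^3)$ over $\mathbb Z_p^2$, which is $O(1/p)$. So $\sum_{b\le R}\rho(b)\ll(\log2R)^{O(1)}$. ∎

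Let $I$ be one of the intervals defining $\mathcal Y$. Sorting $y$ by its least prime factor in $I$ gives
$$f(\alpha)=\sum_{p\in I}f_p(p^3\alpha), \tag{6.3}$$
where $f_p(\alpha)$ is the sum of $e(\alpha y^3)$ over some set of positive integers $y\le Y/p$. In particular,
$$\int_0^1|f_p|^4\ll Y^2/p^2. \tag{6.4}$$

**Lemma 6.2.** *Suppose that $2p^3R^2<N$ and $d\mid p^3$. The integral of $|f_p(p^3\alpha)|^4$ over the arcs of $\mathfrak M(R)$ with $(q,p^3)=d$ is $O(dp^{-5}Y^2)$.*

*Proof.* Multiplication by $p^3$ maps the arc at $a/q$ injectively into the arc
$$|q'\alpha-a'|\le p^3R/N,\qquad q'=q/d,\quad a'=ap^3/d.$$
These larger arcs are disjoint for distinct reduced fractions $a'/q'$ modulo $1$, because $2p^3R^2<N$. Each $a'/q'$ arises from at most $d$ fractions $a/q$. A change of variable bounds the integral by $dp^{-3}\int_0^1|f_p|^4$, and (6.4) completes the proof. ∎

### 6.3. The three ranges

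*Small $R$.* Suppose that $R\le N^{1/3-\kappa/2}$. By (6.1) and Lemma 6.1,
$$\frac{J(R)}R\ll R^\varepsilon\,(Z^2R^{-1/3}+R)\,\frac{Y^2}N=R^\varepsilon\left(R^{-1/3}+\frac RY\right).$$
For small $\varepsilon$, the sum over these $R$ is bounded.

*Intermediate $R$.* Suppose that $N^{1/3-\kappa/2}<R\le N^{0.48}$. Use (6.3) with $I=I_*$, and on the arc at $a/q$ separate the primes according to whether they divide $q$.

By Lemma 6.2 and Minkowski's inequality, the primes $p\nmid q$ contribute a function whose $L^4$ norm on $\mathfrak M(R)$ is
$$\ll Y^{1/2}\sum_{p>N^\kappa}p^{-5/4}\ll Y^{1/2}N^{-\kappa/4}.$$
At most $1/\kappa$ primes of $I_*$ divide any given $q$. By Hölder's inequality and (6.4), the fourth moment of their contribution is
$$\ll\sum_{p>N^\kappa}Y^2p^{-2}\ll Y^2N^{-\kappa}.$$
Thus $\int_{\mathfrak M(R)}|f|^4\ll Y^2N^{-\kappa}$.

Lemma 6.1 gives $\int_{\mathfrak M(R)}|g|^4\ll R^2Z^2N^{-1+\kappa/2+\varepsilon}$. Since $YZ=\sqrt N$, Cauchy's inequality yields $J(R)/R\ll N^{-\kappa/4+\varepsilon}$. The sum over these $R$ is $o(1)$.

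*Large $R$.* Suppose that $R>N^{0.48}$, and put $H=\sqrt N/R<N^{1/50}$. There are $O(1)$ values of $R$ with $H<P_2^2$. For each of them, the complete fourth moments of $f$ and $g$ give $J(R)\ll YZ\ll R$.

Otherwise $P_{i+1}^2\le H<P_{i+2}^2$ for some $i\ge1$. Then $P_{i+1}\le N^{1/100}$, so we may use (6.3) with $I=I_i$. Every $p\in I_i$ satisfies $2p^3R^2<N$. For $d\mid p^3$, the first term dominates in the fourth moment bound of Lemma 6.1. Splitting the arcs according to $(q,p^3)$ and applying Lemma 6.2, we obtain
$$\int_{\mathfrak M(R)}|g(\alpha)f_p(p^3\alpha)|^2\,d\alpha\ll\sum_{d\mid p^3}\left(\frac{R^2Z^2}{dN}\right)^{1/2}\left(\frac{dY^2}{p^5}\right)^{1/2}\ll Rp^{-5/2}.$$
Minkowski's inequality now gives
$$\frac{J(R)}R\ll\Big(\sum_{p>P_i}p^{-5/4}\Big)^2\ll P_i^{-1/2}.$$

Each $i$ accounts for $O(\log P_{i+2})=O(i^4\log P_i)$ values of $R$, and the series $\sum_ii^4P_i^{-1/2}\log P_i$ converges. This proves (6.2), and with it Theorem 1.3. ∎
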